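\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{defn}{Definition}[section]
\numberwithin{equation}{section}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bJ}{\mathbf{J}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[X-ray transforms on smooth line complexes]{Uniqueness and nonuniqueness for X-ray transforms restricted to smooth line complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether a function with small support is determined by its integrals over a smooth $n$-parameter family of lines in $\rr^n$. For $n=3$ we prove that it is, under an open and dense condition on the $2$-jet of the family, without Gelfand admissibility or analyticity. For every $n\ge4$ we prove that no nonempty open condition on a finite jet suffices. The proofs use a Carleman estimate for John's equation and an iteration of Nash type that exploits the folds and cusps of the canonical relation.
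\end{abstract}
\maketitle

\section{Introduction}

Write points of $\rr^n$ as $(x',t)\in\rr^{n-1}\times\rr$, and describe a line by its intercept $p$ and its slope $\omega$. The X-ray transform of a compactly supported function $f$ is
\[
Xf(p,\omega)=\int f(p+t\omega,t)\,dt,\qquad p,\omega\in\rr^{n-1}.
\]
For $n\ge3$ it depends on more variables than $f$ does. A \emph{line complex} is an $n$-dimensional submanifold $\cF$ of the space of lines. A basic problem of integral geometry, going back to Gelfand and Graev \cite{GeGr68}, is to decide when the restriction $X_\cF f$ of $Xf$ to $\cF$ determines $f$.

\begin{defn}
Let $x_0\in l_0\in\cF$. The complex is {\bf regular} at $(l_0,x_0)$ if the projection from $\{(l,x):x\in l\in\cF\}$ to $\rr^n$ is a submersion there. It is {\bf curved} there if, in addition, the cone of lines of $\cF$ through $x_0$ has nonzero curvature along $l_0$. We call $X_\cF$ {\bf locally injective} at $x_0$ if it is injective on $C_c^\infty(\cU)$ for some neighborhood $\cU$ of $x_0$.
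\end{defn}

Take $x_0$ to be the origin and $l_0$ the $t$-axis. Near $l_0$ a regular complex has the form $\omega=\gamma(z)$, where $z=(p,\theta)\in\rr^{n-1}\times\rr$, $\gamma(0)=0$ and $\gamma_\theta\ne0$. We write
\[
X_\gamma f(z)=Xf(p,\gamma(z)),\qquad a_k=(\gamma_p)^k\gamma_\theta\quad(k=0,1,2),
\]
where $\gamma_p$ is the Jacobian matrix in $p$. Curvature means that $\gamma_\theta(0)$ and $\gamma_{\theta\theta}(0)$ are independent. For $n=3$ we also put
\[
\kappa=\det(a_0,a_1).
\]
The complex is Gelfand-admissible, meaning that the cones at the points of each of its lines are tangent along that line, exactly when $\kappa\equiv0$.

Inversion and support theorems are well developed for admissible complexes; see Tuy \cite{Tu83}, Greenleaf and Uhlmann \cite{GrUh89}, Boman and Quinto \cite{BoQu93}, and Palamodov \cite{Pa04}. Admissibility is a differential equation, however, and a typical complex does not satisfy it. The regularity theory of $X_\cF$ covers both situations. A curved complex in $\rr^3$ gives a canonical relation with fold and blowdown singularities if $\kappa\equiv0$, and with two-sided folds if $\kappa\ne0$. Sharp $L^p$-Sobolev estimates for these two classes are due to Bentsen \cite{Be21} and to Pramanik and Seeger \cite{PrSe21}, respectively.

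Much less is known about uniqueness when admissibility fails. Analytic complexes in any dimension can be treated with the support theorem of Mazzucchelli, Salo and Tzou \cite{MaSaTz23}; see also the survey \cite{JaRa26}. That method does not apply to smooth complexes. Neither does perturbation from a model operator, because a small piece of a complex leaves an open set of covectors invisible. Our first result supplies the missing uniqueness theorem in three dimensions.

\begin{thm}\label{unique}
Let $\cF$ be a $C^2$ line complex in $\rr^3$ that is regular and curved at $(l_0,x_0)$. Suppose that $\kappa\ge0$ near $l_0$ or that $\kappa\le0$ near $l_0$. Then $X_\cF$ is injective on $C^1_c(\cU)$ for some neighborhood $\cU$ of $x_0$. Moreover, there are a disc $\Omega$ of slopes and an $\alpha\in(0,1)$ such that
\begin{equation}\label{holder}
\|Xf\|_{L^2(\rr^2\times\Omega)}\le C\|f\|_{C^1}^{1-\alpha}\|X_\cF f\|_{C^1}^{\alpha},\qquad f\in C_c^1(\cU).
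\end{equation}
\end{thm}

Here $\cF$ may be replaced by any neighborhood of $l_0$ in $\cF$. The sign hypothesis holds on the union of $\{\kappa\ne0\}$ and the interior of $\{\kappa=0\}$, which is open and dense in $\cF$. Since submersions are open maps, it follows that \emph{every regular curved $C^2$ complex in $\rr^3$ is locally injective on an open dense subset of the region that it sweeps out}. A global version is given in Proposition \ref{global}.

Our second result shows that Theorem \ref{unique} fails without curvature, and that it has no analogue in any higher dimension.

\begin{thm}\label{nonunique}
Let $\gamma^0$ be smooth near $z=0$, with $\gamma^0(0)=0$. Assume one of the following.
\begin{enumerate}
\item[(a)] $n\ge4$, and at $z=0$ each of the triples $\{a_0,a_1,a_2\}$ and $\{a_0,a_1,\gamma^0_{\theta\theta}\}$ is linearly independent.
\item[(b)] $n=3$ and $\gamma^0(p,\theta)=(\theta,p_1)$.
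\end{enumerate}
Then there is a compact neighborhood $Q$ of $0$ such that $\gamma^0$ is a limit in $C^\infty(Q)$ of smooth maps $\gamma$ with the following two properties. The difference $\gamma-\gamma^0$ vanishes to infinite order on $\{p=0\}$. Every neighborhood of the origin contains the support of a nonzero $f\in C_c^\infty(\rr^n)$ with $X_\gamma f=0$ on $Q$.
\end{thm}

Condition (a) is open and dense among $2$-jets. Thus an open dense set of $2$-jets guarantees local injectivity in $\rr^3$, whereas for $n\ge4$ no nonempty open set of jets of any finite order does. Earlier counterexamples of Boman \cite{Bo93} and of Goncharov and Novikov \cite{GoNo19} are obtained by inserting a weight. In Theorem \ref{nonunique} there is no weight and the curves are straight lines. The theorem concerns the piece of the complex parametrized by $Q$. We do not know whether the sign hypothesis in Theorem \ref{unique} can be removed.

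To prove Theorem \ref{unique} we regard $X_\cF f$ as Dirichlet data for John's ultrahyperbolic equation \cite{Jo38} on the convex side of $\cF$. The multiplier argument is of the classical Carleman type \cite[Ch.~VIII]{Ho63}; see \cite{Je20} for other boundary estimates for ultrahyperbolic operators. The point is that the boundary term contains the factor $\kappa$, and the small support of $f$ lets us tilt the weight so that this term has a favorable sign.

For Theorem \ref{nonunique} we place waves at two mirror points of a line, where their integrals cancel, as in \cite{StUh13,MoStUh15}. We then make the complex oscillate with the same phase. As in Nash's construction \cite{Na54}, the product of the two oscillations has a mean value, which we use to remove a prescribed error. Each wave may also be seen by a second line of the complex, and there it creates a new error. For a curved complex in $\rr^3$ the two new errors occur on opposite sides of the original value of $\theta$. For $n\ge4$ the canonical relation has cusps, and we can put both on the same side. Repeating the step moves them out of $Q$.

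The paper is arranged as follows. Section \ref{examples} contains examples, and Section \ref{setup} collects geometric identities and derivative bounds. Theorem \ref{unique} is proven in Section \ref{L2}. In Section \ref{reduction} we reduce Theorem \ref{nonunique} to a correction step, Proposition \ref{step}. The waves needed for this step are built in Section \ref{waves}, and the step is carried out in Section \ref{correction}.

\section{Some Examples}\label{examples}

\subsection{Parabolic cones and horizontal lines in $\mathbb H^1$}
Let $n=3$ and $\gamma=(\theta,c\theta^2+c'p_1)$, so that $\kappa=c'$. For $c\ne0$ and $c'=0$ this is the usual translation invariant model. If $cc'\ne0$ the complex is not admissible, and Theorem \ref{unique} applies to it and to all its small $C^2$ perturbations.

For $c=0$ and $c'=1$ we obtain the lines annihilated by the contact form $dx_2-x_1\,dt+t\,dx_1$. These are horizontal lines of the Heisenberg group, and their cones are planes. The perturbations in Theorem \ref{nonunique}(b) satisfy every hypothesis of Theorem \ref{unique} except curvature.

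\subsection{The moment curve}
For $n\ge4$ let
\[
\gamma^0(p,\theta)=(\theta,\ \theta^2+cp_3,\ \theta^3+cp_1,\ \theta^4,\dots,\theta^{n-1}).
\]
When $c=0$ this is the complex of Christ and Erdo\u{g}an \cite{ChEr02}, and the Fourier slice theorem shows that its transform is injective on $C_c^\infty$. When $c\ne0$, the vectors $a_0,a_1,a_2,\gamma^0_{\theta\theta}$ at the origin are nonzero multiples of the first, third, second and second coordinate vectors, so (a) holds. Hence the moment curve complex is a $C^\infty$ limit of germs of complexes that are not locally injective.

\section{Initial Setup}\label{setup}

\subsection{Cones and mirror points}
For small $|t|$ define
\begin{equation}\label{Vt}
\pi_t(z)=p+t\gamma(z),\qquad w_t=(I+t\gamma_p)^{-1}\gamma_\theta,\qquad V_t=\partial_\theta-t\,w_t\cdot\nabla_p.
\end{equation}
Then $w_t=a_0-ta_1+t^2a_2+O(t^3)$, $V_t\gamma=w_t$ and $V_t\pi_t=0$. The line with parameter $z$ consists of the points $(\pi_t(z),t)$, so the integral curves of $V_t$ parametrize the cones of the complex.

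The tangent plane of such a cone is spanned by the line and $(w_t,0)$. For $n=3$ it is independent of $t$ exactly when $\kappa=0$. A linear change in $x'$, a change of the parameter $\theta$, or a small translation in $t$ multiplies $\kappa$ by a nonvanishing factor.

The canonical relation of $X_\gamma$ relates the covector $(\xi,-\xi\cdot\gamma(z))$ at $(\pi_t(z),t)$ to the covector $(\eta,\zeta)=\xi\cdot d\pi_t$ at $z$. Explicitly,
\begin{equation}\label{canonical}
\xi=(I+t\gamma_p^\intercal)^{-1}\eta,\qquad \zeta=t\,\eta\cdot w_t.
\end{equation}
Different solutions $t$ for the same $(z,\eta,\zeta)$ are called mirror points. With $\eta$ fixed,
\begin{equation}\label{jacobian}
\partial_t(t\,\eta\cdot w_t)=\eta\cdot(I+t\gamma_p)^{-2}\gamma_\theta=\xi\cdot w_t .
\end{equation}

\subsection{Bounds for derivatives}
Let $\|a\|_{C^m}$ be the supremum of all derivatives of $a$ of order at most $m$ on its domain. For $K\ge1$ put
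\[
\Theta_K(m)=(m+2)^{K(m+1)},\qquad \|a\|_K=\sup_{m\ge0}\frac{\|a\|_{C^m}}{\Theta_K(m)}.
\]
We say that $a$ is \emph{$K$-bounded} if $\|a\|_K\le1$. Note that $\|a\|_{K+1}\le\frac12\|a\|_K$. We write $\log$ for the logarithm to base $2$.

\begin{lem}\label{calculus}
The following hold with $C$ depending only on the dimensions.
\begin{enumerate}
\item[(i)] $\|\partial a\|_{CK}\le\|a\|_K$ and $\|ab\|_{CK}\le\|a\|_K\|b\|_K$. If the map $\Psi$ is $K$-bounded, then $\|a\circ\Psi\|_{CK}\le\|a\|_K$.
\item[(ii)] The inverse of a $K$-bounded diffeomorphism defined in a subset of the unit ball, with $|\det D\Psi|\ge2^{-K}$, is $CK$-bounded. The corresponding statement holds for implicit functions. If $a\ge2^{-K}$ is $K$-bounded, then $1/a$ and $\sqrt a$ are $CK$-bounded.
\item[(iii)] For $\rho\le\frac12$ there is a $C\log(1/\rho)$-bounded cutoff that is supported in a given open ball of radius $\rho$ and equals $1$ on the concentric ball of radius $\rho/2$.
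\end{enumerate}
\end{lem}

\begin{proof}
By induction, a derivative of order $m$ of a function in (i) or (ii) is a sum of at most $(m+2)^{C(m+1)}$ monomials. Their factors are derivatives of the given functions and, in (ii), the quantities $(\det D\Psi)^{-1}$ or $a^{\pm1/2}$. Each monomial has at most $C(m+1)$ factors, whose orders add up to at most $C(m+1)$. After normalizing $a$ and $b$ in (i), it is therefore bounded by $\Theta_K(m)^{C'}=\Theta_{C'K}(m)$. For (iii), rescale a fixed cutoff of Gevrey class $2$.
\end{proof}

The same count gives the bound $\Theta_K(m)^C$ for an expression formed from $K$-bounded functions by $O(m+1)$ successive differentiations and multiplications.

\section{Weighted $L^2$ Estimates}\label{L2}

In this section $n=3$, and the notation introduced here is not used later. Let $\cF=\{\omega_2=g(p,\omega_1)\}$ with $g\in C^1(\rr^3)$, and take $\theta=\omega_1$. Then $\kappa=g_{p_1}+g_\theta g_{p_2}$. Put
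\[
D=\{\omega_2\ge g(p,\omega_1)\},\qquad \bn=\nabla_{p,\omega}(\omega_2-g).
\]
Let $G$ be the symmetric matrix with $\dv G\nabla=2(\partial_{p_1}\partial_{\omega_2}-\partial_{p_2}\partial_{\omega_1})$. It has trace zero, $G^2=I$, and $\bn\cdot G\bn=-2\kappa$. For $a>0$ and $b\in\rr$ let
\[
\varphi=bp_1-\omega_2+\tfrac a2(|p|^2+|\omega|^2),\qquad Z=G\nabla\varphi .
\]
Then
\begin{equation}\label{Zn}
Z\cdot\bn=b+g_{p_1}+a\,(p_1-\omega_2g_{p_1}+p_2g_\theta+\omega_1g_{p_2}).
\end{equation}

\begin{prop}\label{carleman}
Let $\cU\subset\rr^3$ be an open ball, and let $\chi\in C_c^\infty(\rr^2)$ be nonnegative and equal to $1$ on a disc $\Omega$. Let $\cK$ be the compact set of lines that meet $\overline\cU$ and have slope in $\supp\chi$. Assume the following.
\begin{enumerate}
\item[(i)] $\nabla\varphi\ne0$ on $\cK$, and $\kappa\,Z\cdot\bn\le0$ on $\cK\cap\cF$.
\item[(ii)] There are numbers $m_0<m_1$ such that the lines of $\cK$ with $\omega\in\Omega$ lie in $D\cap\{\varphi\ge m_1\}$, and $\varphi\le m_0$ on $\cK\cap D\cap\{\omega\in\supp\nabla\chi\}$.
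\end{enumerate}
Then \eqref{holder} holds, with the norm of $X_\cF f$ taken on $\cK\cap\cF$, and $X_\cF$ is injective on $C_c^1(\cU)$.
\end{prop}

\begin{proof}
By mollification it suffices to prove \eqref{holder} for real $f\in C_c^\infty(\cU)$. Differentiating under the integral shows that $\dv G\nabla Xf=0$. For $\sigma\ge1$ let $U=e^{\sigma\varphi}Xf$ and $q=Z\cdot\nabla\varphi$. Since $\dv Z=0$,
\[
\dv G\nabla U+\sigma^2qU=2\sigma Z\cdot\nabla U.
\]
Define
\[
\bJ=2(Z\cdot\nabla U)\,G\nabla U-(\nabla U\cdot G\nabla U-\sigma^2qU^2)Z .
\]
The Jacobian matrix of $Z$ is $aG$, and $Z\cdot\nabla q=2a|\nabla\varphi|^2$. Hence
\[
\dv\bJ=4\sigma(Z\cdot\nabla U)^2+2a|\nabla U|^2+2a\sigma^2|\nabla\varphi|^2U^2 .
\]
The field $\chi(\omega)\bJ$ is supported in $\cK$, so the divergence theorem gives
\begin{equation}\label{energy}
2a\sigma^2\int_D\chi|\nabla\varphi|^2U^2\le-\int_D\nabla\chi\cdot\bJ-\int_{\cF}\chi\,\bJ\cdot\bn\,dp\,d\theta .
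\end{equation}

Let $M=\|f\|_{C^1}$ and $\eps=\|X_\cF f\|_{C^1(\cK\cap\cF)}\le CM$. On $\cF$ we have $\nabla U=U_{\omega_2}\bn+(\nabla_{p,\theta}(U|_\cF),0)$. Therefore, on $\cK\cap\cF$,
\[
\bJ\cdot\bn=-2\kappa\,(Z\cdot\bn)\,U_{\omega_2}^2+O(\sigma^2e^{C\sigma}M\eps).
\]
The first term is nonnegative by (i). Using (ii) for the other two integrals in \eqref{energy}, we get
\[
\|Xf\|_{L^2(\rr^2\times\Omega)}^2\le C\big(e^{-2(m_1-m_0)\sigma}M^2+e^{C\sigma}M\eps\big),\qquad\sigma\ge1 .
\]
Optimizing in $\sigma$ proves \eqref{holder}.

If $X_\cF f=0$, then $Xf=0$ on $\rr^2\times\Omega$. The Fourier transform of $Xf(\cdot,\omega)$ is $\widehat f(\xi,-\xi\cdot\omega)$. Thus the analytic function $\widehat f$ vanishes on an open set, and $f=0$.
\end{proof}

\subsection{A Model Case}
For the following complexes the support need not be small.

\begin{prop}\label{global}
Suppose that $g\in C^1(\rr^3)$ satisfies $|g(p,\theta)-\theta^2|\le C(1+|\theta|+|p_1|)$, that $g_{p_1}$ is bounded, and that $\kappa$ does not change sign. Then $X_\cF$ is injective on $C_c^1(\rr^3)$.
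\end{prop}

\begin{proof}
Fix a ball $\cU$, and choose $b$ with $|b|>1+\sup|g_{p_1}|$ and $b\kappa\le0$. Lines meeting $\overline\cU$ satisfy $|p_1|\le C(1+|\omega_1|)$. Let $\Omega$ be the unit disc centered at $(0,T)$. For large $T$, all such lines with slope in $\Omega$ lie in $D$.

On the lines of $D$ that meet $\overline\cU$ we have $\omega_2\ge\omega_1^2/2-C$, so $bp_1-\omega_2\to-\infty$ as $|\omega|\to\infty$. Hence (ii) holds with $a=0$ if $\chi=1$ on a large enough disc. By compactness of $\cK$ and \eqref{Zn}, both (i) and (ii) hold for small $a>0$.
\end{proof}

\subsection{Proof of Theorem \ref{unique}}
After a linear change in $x'$ we have $\gamma_\theta(0)=(1,0)$ and $\gamma_{\theta\theta}(0)=(0,2)$. Then $\cF$ is locally a graph $\omega_2=g(p,\omega_1)$, and we extend $g$ to $\rr^3$. For small $s\in(0,1)$,
\[
\tfrac12\theta^2-C|p|\le g(p,\theta)\le2\theta^2+C|p|,\qquad |p|,|\theta|\le s .
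\]
Take $\chi$ supported in $\{|\omega|<s\}$ and equal to $1$ for $|\omega|\le s/2$. Let $\cU=B(0,r)$ with $r\ll s^2$, so that $|p|\le2r$ on $\cK$. Choose $a=\frac13$ and $|b|=|g_{p_1}(0)|+2$, with $b\kappa\le0$. By \eqref{Zn}, condition (i) holds if $s$ is small.

On $\cK\cap D$ we have $\omega_1^2\le2\omega_2+Cr$ and $\omega_2^2\le|\omega_2|\le\omega_2+Cr$. Hence $\varphi\le-|\omega|^2/6+Cr$ there, and we may take $m_0=-s^2/24+Cr$.

Let $\Omega$ have center $(0,s^2/100)$ and radius $s^2/200$. For small $r$, the lines of $\cK$ with slope in $\Omega$ lie in $D$ and satisfy $\varphi\ge-3s^2/200-Cr>m_0$. This verifies (ii), and Proposition \ref{carleman} applies. \qed

\section{Reduction to a Correction Step}\label{reduction}

From now on $\gamma^0$ is as in Theorem \ref{nonunique}, and constants depend only on $\gamma^0$. In case (a), neither $a_2$ nor $\gamma^0_{\theta\theta}$ is orthogonal to all of $\{a_0,a_1\}^\perp$. After replacing $\theta$ by $-\theta$ if necessary, we can therefore choose a unit vector $v$ such that, at $z=0$,
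\begin{equation}\label{v}
v\cdot a_0=v\cdot a_1=0,\qquad v\cdot a_2<0<v\cdot\gamma^0_{\theta\theta}.
\end{equation}
In case (b) let $v=(0,1)$. Put $Q=\{|p|\le d_0,\ |\theta|\le d_0\}$ and $Q'=2Q$. Here $d_0\le\frac1{10}$ is a small constant, fixed in the proof of Lemma \ref{phase}, such that $|\gamma^0|\le\frac12$ on $Q'$.

\begin{prop}\label{oneball}
For small $r>0$ let $p^*=(4r,0,\dots,0)$. There are a smooth map $\gamma^{(r)}$ on $Q'$ and a smooth function $f^{(r)}\ne0$, supported in $\{|x'-p^*|+|t|\le r\}$, such that $X_{\gamma^{(r)}}f^{(r)}=0$ on $Q$. As $r\to0$ we have $\|\gamma^{(r)}-\gamma^0\|_{C^m}=O(r^l)$ for all $m$ and $l$.
\end{prop}

\begin{proof}[Proof that Proposition \ref{oneball} implies Theorem \ref{nonunique}]
Let $\chi$ be smooth, supported in $\{|p|<2\}$ and equal to $1$ for $|p|\le1$. Put
\[
\gamma=\gamma^0+\sum_{r=4^{-k},\ k\ge k_0}\chi\Big(\frac{p-p^*(r)}r\Big)(\gamma^{(r)}-\gamma^0).
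\]
The terms have disjoint supports, and each vanishes near $\{p=0\}$. The sum converges in $C^\infty$ and tends to $0$ as $k_0\to\infty$. If $|p-p^*(r)|\le r$, then $\gamma=\gamma^{(r)}$. All other lines miss the support of $f^{(r)}$, because $|\gamma|\le1$. Thus $X_\gamma f^{(r)}=0$ on $Q$ for every $r$ in the sum.
\end{proof}

Fix a small $r$ and define
\[
h(z)=\max\{r-|p-p^*|,0\}.
\]
In case (b) let $\gamma_1=\gamma^0$. In case (a), extend $\gamma^0$ to a map in $C_c^\infty$ and let $\gamma_1$ be its smooth truncation to frequencies at most $1/r$. In both cases $\gamma_1$ is $C\log(1/r)$-bounded on $Q'$, and $\|\gamma_1-\gamma^0\|_{C^m}=O(r^l)$ for all $m$ and $l$. All the maps $\gamma$ that we use will satisfy
\begin{equation}\label{close}
|\partial^\alpha(\gamma-\gamma_1)(z)|\le h(z)^6,\qquad |\alpha|\le6,\ z\in Q'.
\end{equation}
To a point $z^0=(p^0,\theta^0)\in Q$ with $h(z^0)>0$ we attach
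\[
\delta=h(z^0)^2,\qquad \rho=\delta^{n_1},\qquad B=B(z^0,\rho).
\]
The constant $n_1\ge5$ is fixed in Section \ref{waves}.

The next proposition is the main step. It exchanges an error near $z^0$ for an error at larger values of $\theta$, up to a negligible remainder.

\begin{prop}\label{step}
There is a constant $C_0\ge1$ such that the following holds for small $r$. Let $\gamma$ satisfy \eqref{close}, and let $f$ be real and supported in $\{|t|\le1\}$. Suppose that $\gamma$ and $f$ are $K$-bounded and that $h(z^0)\ge2^{-K}$. Let $N\ge3$ be an integer, and let
\[
K'=C_0K\log N,\qquad 0<\eps\le2^{-K'}.
\]
Let $e\in C_c^\infty(B(z^0,\rho/2))$ be real with $\|e\|_K\le\eps^2$. Then there are real smooth functions $\beta,\tilde f,e^+,e^\flat$ such that
\begin{gather}
X_{\gamma+\beta v}(f+\tilde f)=X_\gamma f-e+e^++e^\flat\quad\text{on }Q',\label{stepid}\\
\|\beta\|_{K'},\ \|\tilde f\|_{K'},\ \|e^+\|_{K'}\le\eps,\qquad\|e^\flat\|_{K'}\le2^{-N}.\notag
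\end{gather}
Their supports satisfy $\supp\beta\subset B$, $\supp e^\flat\subset\{|p-p^0|\le5\delta\}$, and
\begin{align}
\supp\tilde f&\subset\{|x'-p^0|\le3\delta,\ \delta/2\le|t|\le2\delta\},\label{suppf}\\
\supp e^+&\subset\{\theta\ge\theta^0+\delta^3,\ |p-p^0|\le C\delta(\theta-\theta^0)\}.\label{suppe}
\end{align}
\end{prop}

\subsection{Iteration of the Correction Step}
We deduce Proposition \ref{oneball} from Proposition \ref{step}. Let $n_2=2nn_1+1$, and for $k\ge1$ put
\[
h_k=2^{-k}r,\qquad K_k=\exp(h_k^{-n_2-1}),\qquad N_k=\lceil\exp(h_k^{-n_2-2})\rceil .
\]
We construct $K_k$-bounded $\gamma_k$ and $f_k$, with $\gamma_k$ satisfying \eqref{close}, and functions $e_k$ on $Q'$ such that
\begin{equation}\label{induction}
X_{\gamma_k}f_k=e_k\text{ on }Q,\qquad \|e_k\|_{K_k}\le2^{-N_k},\qquad\supp e_k\subset\{h\ge h_k\}.
\end{equation}
For $k=1$, let $f_1$ be $2^{-N_1}$ times a cutoff from Lemma \ref{calculus} for the ball of radius $r/4$ about $(p^*,0)$, and let $e_1=X_{\gamma_1}f_1$.

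Assume \eqref{induction}, and let
\[
\cE=\{z\in Q:h(z)\exp\theta\ge h_k\exp(-d_0)\}.
\]
This set contains $Q\cap\supp e_k$, and $h\ge\frac45h_k$ on it. Put $\rho_k=(h_k/2)^{2n_1}$. Cover $\cE$ by open balls $B_\nu=B(z^\nu,\rho_k/4)$, $1\le\nu\le\bar\nu$, with $z^\nu\in\cE$ and $\bar\nu\le h_k^{-n_2}$. Number them so that $\theta^\nu$ is nondecreasing. Let $\chi_\nu$ be a cutoff from Lemma \ref{calculus} that is supported in $B(z^\nu,\rho_k/2)$ and equals $1$ on $B_\nu$.

We correct the error on these balls in order, using $N=N_{k+1}$ and $\eps_\nu=2^{-N_k2^{-\nu}}$. Before step $\nu$, the current $\gamma$ and $f$ will be $K(\nu)$-bounded. We will also have $X_\gamma f=E_\nu+E^\flat_\nu$ on $Q$, where
\begin{equation}\label{sweep}
\|E_\nu\|_{K(\nu)}\le\eps_\nu^2,\qquad\|E_\nu^\flat\|_{K(\nu)}\le2^{-N},\qquad Q\cap\supp E_\nu\subset\cE\setminus\bigcup_{\mu<\nu}B_\mu .
\end{equation}
Initially $K(1)=K_k$, $E_1=e_k$ and $E_1^\flat=0$. At step $\nu$ we apply Proposition \ref{step} with $z^0=z^\nu$, $e=\chi_\nu E_\nu$, $K=CK(\nu)$ and $\eps=\eps_\nu$. We replace $(\gamma,f)$ by $(\gamma+\beta v,f+\tilde f)$, and set
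\[
E_{\nu+1}=(1-\chi_\nu)E_\nu+e^+,\qquad E^\flat_{\nu+1}=E^\flat_\nu+e^\flat,\qquad K(\nu+1)=K'+1 .
\]

The norm bounds are preserved because $\eps_\nu=\eps_{\nu+1}^2$. By \eqref{suppe} and the ordering of the balls, $e^+$ vanishes on $B_\mu$ for $\mu\le\nu$. On its support we also have
\[
h(z)\ge h(z^\nu)\big(1-Cr(\theta-\theta^\nu)\big)\ge h(z^\nu)\exp(\theta^\nu-\theta).
\]
Thus $Q\cap\supp e^+\subset\cE$, and \eqref{sweep} holds for $\nu+1$.

We must check that the hypotheses of Proposition \ref{step} hold at every step. For small $r$, taking logarithms shows that
\[
K(\nu)\le K_k(C\log N_{k+1})^{\bar\nu}\le K_{k+1}\quad(\nu\le\bar\nu+1),\qquad N_k2^{-\bar\nu}\ge K_{k+1}^2 .
\]
Hence $\eps_\nu\le2^{-K_{k+1}^2}\le2^{-K'}$, and clearly $h(z^\nu)\ge2^{-K}$. For $m\le1/h_k$, the $C^m$ norms of all the increments $\beta$ and $\tilde f$ made in stage $k$ add up to at most
\begin{equation}\label{increments}
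2\bar\nu\,2^{-K_{k+1}^2}(m+2)^{K_{k+1}(m+1)}\le\exp(-1/h_k).
\end{equation}
The functions $\beta$ and $e^\flat$ of this stage are supported in $\{h\ge h_{k+1}\}$. So at any step, the left side of \eqref{close} is at most $\sum_{k:\,h_k\le2h(z)}\exp(-1/h_k)\le h(z)^6$, as required.

After step $\bar\nu$, the function $E_{\bar\nu+1}$ vanishes on $Q$. This gives \eqref{induction} for $k+1$, with $e_{k+1}=E^\flat_{\bar\nu+1}$.

By \eqref{increments}, $\gamma_k$ and $f_k$ converge in $C^\infty$ to limits $\gamma^{(r)}$ and $f^{(r)}$, and $\|\gamma^{(r)}-\gamma_1\|_{C^m}\le\exp(-1/r)$ for $m\le1/r$. Since $\sup|e_k|\le2^{K_k-N_k}\to0$, we have $X_{\gamma^{(r)}}f^{(r)}=0$ on $Q$. By \eqref{suppf}, every increment $\tilde f$ is supported in $\{|x'-p^*|+|t|\le r\}$ and vanishes on $\{t=0\}$. Thus $f^{(r)}$ has the required support, and $f^{(r)}(p^*,0)=2^{-N_1}\ne0$. \qed

\section{Waves at Mirror Points}\label{waves}

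Let $\gamma$, $z^0$ and $K$ be as in Proposition \ref{step}. By \eqref{close}, $\|\gamma\|_{C^6}\le C$. The sizes of all neighborhoods below depend only on this bound and on $\delta$, and not on $K$.

\subsection{The Phase}

\begin{lem}\label{phase}
There is a quadratic polynomial $\phi(z)$ with bounded coefficients and constant gradient $\eta=\nabla_p\phi$, where $\eta\cdot v\ge\frac12$, such that $P(z,t)=V_t\phi(z)$ has the following properties for $|z-z^0|\le\delta^4$.
\begin{enumerate}
\item[(i)] $P(z,\cdot)$ has zeros $\tau_j(z)=(-1)^j\delta+O(\delta^2)$, $j=1,2$, depending smoothly on $z$. At these zeros, $|P_t|\ge c\delta^2$ and $V_t^2\phi=2+O(\delta)$.
\item[(ii)] Let $t=\tau_j(z)$ and $\xi_j(z)=(I+t\gamma_p^\intercal(z))^{-1}\eta$. Suppose that $z'\in Q'$ and $\pi_t(z')=\pi_t(z)$. Then $|p'-p|\le C\delta|\theta'-\theta|$. If also $\theta'\le\theta+3\delta^3$, then
\[
|\xi_j(z)\cdot(\gamma(z')-\gamma(z))|\ge c\delta^2|\theta'-\theta| .
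\]
\end{enumerate}
\end{lem}

\begin{proof}
In case (a), evaluate the vectors $a_k$ of $\gamma$ at $z^0$. Let $\eta$ be the orthogonal projection of $v$ onto $\{a_0+\delta^2a_2,\,a_1\}^\perp$. If $d_0$ and $r$ are small, \eqref{v} implies that
\[
\eta\cdot v\ge\tfrac12,\qquad c_0:=-\eta\cdot a_2\ge c,\qquad \eta\cdot\gamma_{\theta\theta}\ge c\ \text{ on }Q'.
\]
Put $\phi=\eta\cdot p+(\theta-\theta^0)^2$. For $|t|\le2\delta$, \eqref{Vt} gives
\[
P=c_0\,t(t^2-\delta^2)+O(\delta^4),\qquad P_t=c_0(3t^2-\delta^2)+O(\delta^3).
\]
We use the two outer zeros. The derivative $P_t$ is \emph{positive at both}.

In case (b), put $\phi=p_2-\delta^2\theta+(\theta-\theta^0)^2$. By \eqref{close} we have $w_t=(1,-t)+O(\delta^3)$, and
\[
P=t^2-\delta^2+O(\delta^4),\qquad P_t=2t+O(\delta^3).
\]
In both cases $V_t^2\phi=2+O(\delta)$, which proves (i).

The first claim of (ii) follows from $p'-p=-t(\gamma(z')-\gamma(z))$. By the contraction principle, the solutions $z'$ form a single integral curve of $V_t$, parametrized by $\theta'\in[-2d_0,2d_0]$. Along it put $q(\theta')=\xi_j(z)\cdot(\gamma(z')-\gamma(z))$. By \eqref{jacobian},
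\[
q(\theta)=0,\qquad q'(\theta)=\xi_j\cdot w_t=-P_t,\qquad q''(\theta')=\xi_j(z)\cdot(V_tw_t)(z').
\]
In case (a), $q''=\eta\cdot\gamma_{\theta\theta}+O(\delta)$ is positive and bounded. Hence $q'\le-c\delta^2$ for all $\theta'\le\theta+3\delta^3$. In case (b), $\gamma^0$ is linear and $h(z')\le2h(z^0)$, so \eqref{close} gives $q''=O(\delta^3)$. Hence $|q'|\ge\delta$ along the whole curve. Integration proves (ii).
\end{proof}

Define $x_j(z)=(\pi_t(z),t)|_{t=\tau_j(z)}$. Differentiating $P(z,\tau_j(z))=0$ gives, at $t=\tau_j(z)$,
\begin{equation}\label{Dx}
V_t\tau_j=-V_t^2\phi/P_t,\qquad Dx_j\,V_t=(V_t\tau_j)(\gamma,1).
\end{equation}
Thus $|\det Dx_j|=|V_t\tau_j|\det(I+t\gamma_p)\ge c$. By the inverse function theorem, $x_j$ is a diffeomorphism on a ball $B(z^0,\delta^{C})$, and its image contains a ball $B(x_j(z^0),\delta^{C'})$. The $C^4$ norms of $x_j$ and $x_j^{-1}$ are at most $\delta^{-C''}$. We take $n_1$ large compared with these exponents. Since $\delta\ge2^{-2K}$, Lemma \ref{calculus} shows that both maps are $CK$-bounded.

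Let $\Phi_j=\phi\circ x_j^{-1}$. The equation $P=0$ and \eqref{canonical} say that $d\phi=\xi_j\cdot d\pi_t$ at $t=\tau_j$. Therefore
\begin{equation}\label{dPhi}
\nabla\Phi_j(x_j(z))=\big(\xi_j(z),\,-\xi_j(z)\cdot\gamma(z)\big).
\end{equation}
Let $Y=t\,v\cdot\nabla_{x'}$, and let $Y_j$ be the pullback of this vector field by $x_j$. Then $y_j:=Y_j\phi=\tau_j\,\xi_j\cdot v$, and so
\begin{equation}\label{gap}
y_2-y_1\ge\delta/2 .
\end{equation}

\subsection{The Transform of a Wave}
For $a\in C_c^\infty(B)$ and real $\lambda$ with $|\lambda|\ge1$, define
\[
W_j^\lambda a=(i\lambda/2\pi)^{1/2}\,(ae^{i\lambda\phi})\circ x_j^{-1},
\]
with the principal square root. This function is supported in the set in \eqref{suppf}. Put $Q^-=Q'\cap\{\theta\le\theta^0+2\delta^3\}$.

\begin{lem}\label{stationary}
There are real differential operators $L_{j,l}$ on $B$, of order at most $2l$, whose coefficients have $C^m$ norms at most $\Theta_K(l+m)^C$, such that for all $N\ge1$ and $m\ge0$,
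\[
\Big\|X_\gamma W_j^\lambda a-e^{i\lambda\phi}\sum_{l<N}(i\lambda)^{-l}L_{j,l}a\Big\|_{C^m(Q^-)}\le|\lambda|^{m+1-N}\Theta_K(N+m)^C\|a\|_{C^{2N+m+2}} .
\]
The operator $L_{j,0}$ is multiplication by a positive function whose reciprocal is $CK$-bounded.
\end{lem}

\begin{proof}
On the line $z'$ the phase is $\Psi(z',t)=\Phi_j(\pi_t(z'),t)$. By \eqref{dPhi},
\[
\Psi_t(z',t)=\xi_j(z)\cdot(\gamma(z')-\gamma(z)),\qquad z=x_j^{-1}(\pi_t(z'),t).
\]
On the support of the integrand we have $z\in B$, $t=\tau_j(z)$ and $\pi_t(z')=\pi_t(z)$.

Suppose first that $z'\in Q^-$ and $|z'-z^0|>2\rho$. Then $L_{j,l}a(z')=0$, and Lemma \ref{phase}(ii) gives $|\Psi_t|\ge c\delta^2\rho\ge2^{-CK}$ on the support of the integrand. We differentiate up to $m$ times in $z'$ and integrate by parts $N$ times in $t$. The count in Lemma \ref{calculus} gives the stated bound.

Now suppose that $|z'-z^0|<3\rho$. At $t=\tau_j(z')$ we have $z=z'$, so $\Psi=\phi(z')$ and $\Psi_t=0$. By \eqref{Dx} and \eqref{jacobian}, at this point
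\[
\Psi_{tt}=-\frac{\xi_j\cdot w_t}{V_t\tau_j}=-\frac{P_t^2}{V_t^2\phi}\le-c\delta^4 .
\]
Taylor's formula gives $\Psi=\phi(z')-\frac12(t-\tau_j(z'))^2\psi(z',t)$, with $\psi\ge c\delta^4$ near the critical point. Then $\sigma=(t-\tau_j(z'))\sqrt\psi$ is a change of variables on an interval $|t-\tau_j(z')|\le\delta^C$. It is $CK$-bounded, and so is its inverse $t(z',\sigma)$. The integrand is supported where $|t-\tau_j(z')|\le C\rho\delta^{-2}$. We fix $n_1$ so large that this set lies inside the interval.

Let $\tilde a(z',\sigma)=a(z)\,\partial_\sigma t$, and let $\widehat a(z',\zeta)$ be its Fourier transform in $\sigma$. Then
\[
e^{-i\lambda\phi(z')}X_\gamma W_j^\lambda a(z')=\Big(\frac{i\lambda}{2\pi}\Big)^{1/2}\int e^{-i\lambda\sigma^2/2}\tilde a\,d\sigma=\frac1{2\pi}\int e^{i\zeta^2/2\lambda}\,\widehat a\,d\zeta .
\]
Expanding the last exponential gives the operators $L_{j,l}a=(2^ll!)^{-1}\partial_\sigma^{2l}\tilde a|_{\sigma=0}$. They are differential operators because $z=z'$ when $\sigma=0$, and $L_{j,0}=|\Psi_{tt}|^{-1/2}$. The remainder after $N$ terms has $C^m$ norm at most $C|\lambda|^{-N}\|\tilde a\|_{C^{2N+m+2}}$. The stated bounds follow from the count in Lemma \ref{calculus}.
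\end{proof}

\section{Proof of Proposition \ref{step}}\label{correction}

Let $\Lambda=N^{C_1K}$, where $C_1$ will be chosen below. We take $C_0\ge2C_1$, so that $\eps\Lambda^2\le1$. Until $C_1$ is chosen, all constants are independent of it.

\subsection{The Profile Equations}
A \emph{profile} is a real trigonometric polynomial $F(z,s)=\sum_\mu\widehat F(z,\mu)e^{i\mu s}$ with smooth coefficients. Write $\langle F\rangle$ for its mean in $s$, and put
\[
\Pi F=F-\langle F\rangle,\qquad F^\sharp(z)=F(z,\Lambda\phi(z)).
\]
If $F$ has mean zero and compact $z$-support in $B$, define
\[
W_jF=\sum_{\mu\ne0}W_j^{\mu\Lambda}\widehat F(\cdot,\mu),\qquad S_jF=\sum_{l<N}\Lambda^{-l}L_{j,l}\partial_s^{-l}F,\qquad D_jF=y_j\partial_sF+\Lambda^{-1}Y_jF.
\]
The function $W_jF$ is real, and $YW_jF=\Lambda W_jD_jF$. By Lemma \ref{stationary}, $X_\gamma W_jF$ is approximated on $Q^-$ by $(S_jF)^\sharp$.

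Let $\chi$ be a cutoff for $B$ from Lemma \ref{calculus}, so that $\chi e=e$. We take
\[
b=\eps\chi(z)\cos s,\qquad\beta=b^\sharp,\qquad\tilde f=W_1F_1+W_2F_2,
\]
where the mean zero profiles $F=(F_1,F_2)$ are to be found. For $u=f+\tilde f$, Taylor's formula reads
\begin{equation}\label{taylor}
X_{\gamma+\beta v}u=\sum_{k=0}^N\frac{\beta^k}{k!}X_\gamma Y^ku+\frac{\beta^{N+1}}{N!}\int_0^1(1-\sigma)^NX_{\gamma+\sigma\beta v}Y^{N+1}u\,d\sigma .
\end{equation}
Apart from the remainders in \eqref{taylor} and Lemma \ref{stationary}, the difference $X_{\gamma+\beta v}u-X_\gamma f$ is therefore equal on $Q^-$ to
\begin{equation}\label{main}
\big(S_1F_1+S_2F_2+\Lambda b\,(G+G^0)\big)^\sharp,
\end{equation}
where
\[
G=\sum_{j=1}^2\sum_{k=1}^N\frac{(\Lambda b)^{k-1}}{k!}S_jD_j^kF_j,\qquad G^0=\Lambda^{-1}\sum_{k=1}^N\frac{b^{k-1}}{k!}X_\gamma Y^kf .
\]
We separate the oscillating part of \eqref{main} from its mean, and consider the system
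\begin{align}
S_1F_1+S_2F_2+\Pi(\Lambda bG)&=-\Pi(\Lambda bG^0),\label{osc}\\
\langle G\cos s\rangle&=-\Lambda^{-1}\eps^{-1}e-\langle G^0\cos s\rangle .\label{mean}
\end{align}
If the left sides exceed the right sides by $r_1$ and $r_2$, then \eqref{main} equals $-e+r_1^\sharp+\Lambda\eps\chi r_2$.

\subsection{Solution of the Profile Equations}
Write $b=\Lambda^{-2}b_0$, and treat $b_0=\eps\Lambda^2\chi\cos s$ as a bounded coefficient. The system becomes
\begin{equation}\label{system}
\sum_{d=0}^{3N}\Lambda^{-d}T_dF=\eps\sum_{d=0}^{3N}\Lambda^{-d}H_d .
\end{equation}
The factor $\eps$ on the right is obtained as follows. In \eqref{osc} it comes from the first factor $b$. In \eqref{mean} we have $\|\eps^{-1}e\|_K\le\eps$. The term $k=1$ of $G^0$ is independent of $s$ and drops out of \eqref{mean}, and each remaining term contains a factor $b$. This also shows that every $H_d$ is supported in $\supp\chi$.

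The leading operator is
\[
T_0F=\Big(\sum_jL_{j,0}F_j,\ \Big\langle\cos s\sum_jy_jL_{j,0}\partial_sF_j\Big\rangle\Big).
\]
By \eqref{gap} it has a right inverse $T_0^{-1}$ that involves no derivatives. Namely, given a mean zero profile $H$ and a function $q(z)$, we solve $T_0F=(H,q)$ by
\[
L_{1,0}F_1=H+a\sin s,\qquad L_{2,0}F_2=-a\sin s,\qquad a=\frac{2\,(q-y_1\langle H\sin s\rangle)}{y_1-y_2}.
\]
We define
\begin{equation}\label{recursion}
F^{(d)}=T_0^{-1}\Big(\eps H_d-\sum_{k=1}^dT_kF^{(d-k)}\Big),\qquad F=\sum_{d<N}\Lambda^{-d}F^{(d)} .
\end{equation}
These profiles have mean zero and are supported in $\supp\chi$. The operator $T_d$ raises the degree in $s$ by at most $d$, and $H_d$ has degree at most $d+1$. Hence $F^{(d)}$ has degree at most $d+1\le N$.

To estimate them, fix an integer $M\ge8N$ and put $R=M^{CK}$ with $C$ large. For $m\le M$ we use the submultiplicative norms
\[
|F|_m=\sum_\mu\sum_{|\alpha|\le m}\frac{\sup|\partial_z^\alpha\widehat F(\cdot,\mu)|}{\alpha!\,R^{|\alpha|}} .
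\]
They satisfy $|\partial_zF|_{m-1}\le R^2|F|_m$, and $|\partial_sF|_m\le R|F|_m$ for profiles of degree at most $N$. The functions $\chi$, $b_0$, $y_j$, $(y_1-y_2)^{-1}$, $L_{j,0}^{-1}$ and the coefficients of $Y_j$ have norm at most $R$. For $l\le N$, the function $X_\gamma Y^lf$ and the coefficients of $L_{j,l}$ have norm at most $R^{l+1}$.

Consider a term of $T_d$ that contains $L_{j,l}$, and contains $l'$ factors $Y_j$ from the expansion of $D_j^k$. It satisfies $d\ge k-1+l+l'$. Its order in $z$ is thus at most $2d$, and $T_d$ has at most $C^{d+1}$ terms. It follows that, for profiles of degree at most $N$,
\[
|T_dF|_{m-2d}\le R^{C(d+1)}|F|_m,\qquad |H_d|_M\le R^{C(d+1)},
\]
and that $T_0^{-1}$ has norm at most $R^C$. Induction in \eqref{recursion} gives $|F^{(d)}|_{M-2d}\le\eps R^{(3C+1)(d+1)}$. Taking $M=8N+m$, we obtain
\begin{equation}\label{Fd}
\sum_\mu\big\|\widehat{F^{(d)}}(\cdot,\mu)\big\|_{C^m}\le\eps\,(N+m)^{CK(d+m+1)}\le\eps\,\Theta_K(N+m)^{C},\qquad d<N.
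\end{equation}

\subsection{The Error Terms}
Let $E=X_{\gamma+\beta v}(f+\tilde f)-X_\gamma f+e$. We claim that
\begin{equation}\label{error}
\|E\|_{C^m(Q^-)}\le\Lambda^{2m+1-N}\,\Theta_K(N+m)^{C_2},\qquad m\ge0,
\end{equation}
with $C_2$ independent of $C_1$. There are three contributions. In listing them we omit factors $\Theta_K(N+m)^C$.

First, the defect in \eqref{system} consists of terms $\Lambda^{-d-d'}T_dF^{(d')}$ with $d+d'\ge N$, and terms $\eps\Lambda^{-d}H_d$ with $d\ge N$. After we put $s=\Lambda\phi$, the preceding bounds show that they contribute $\Lambda^{m-N}$.

Second, we have applied Lemma \ref{stationary} to the Fourier coefficients of $D_j^kF_j$, $k\le N$, and multiplied the result by $(\Lambda\beta)^k/k!$. By \eqref{Fd}, these remainders contribute $\Lambda^{m+1-N}$.

Third, the remainder in \eqref{taylor} has size $\eps^{N+1}\Lambda^{N+2}\le\Lambda^{-N}$. By the chain rule, each derivative costs at most a factor $\Lambda^2$. This proves \eqref{error}.

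For $N\ge3$ we have $\Theta_K(N+m)\le\Theta_K(2N)\Theta_K(2m)\le N^{6KN}\Theta_K(2m)$. Enlarge $C_2$ so that it exceeds the constant in \eqref{Fd}, and choose $C_1=6C_2+1$. Then
\[
\|E\|_{C^m(Q^-)}\le2^{-N}\Lambda^{2m+1}\Theta_K(2m)^{C_2}.
\]
Hence $\|E\|_{CK\log N}\le2^{-N}$ on $Q^-$.

Next, the first bound in \eqref{Fd} shows that the sum of the $C^m$ norms of the Fourier coefficients of $F$ is at most $\eps N\Lambda^{m+1}$ if $m\le N$. It is at most $\eps N\Theta_K(m)^C$ if $m\ge N$. For $|\mu|\le N$, the functions $e^{i\mu\Lambda\phi}$ are $CK\log N$-bounded. Lemma \ref{calculus} now gives
\[
\|\beta\|_{CK\log N},\ \|\tilde f\|_{CK\log N},\ \|X_\gamma\tilde f\|_{CK\log N}\le\eps .
\]

Finally, choose a $CK$-bounded function $\chi^-(\theta)$ that equals $1$ for $\theta\le\theta^0+\delta^3$ and $0$ for $\theta\ge\theta^0+2\delta^3$. Put
\[
e^\flat=\chi^-E,\qquad e^+=(1-\chi^-)E=(1-\chi^-)X_\gamma\tilde f .
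\]
The last equality holds because $\beta$ and $e$ are supported in $B$. This gives \eqref{stepid}, and the norm bounds hold once $C_0$ is large.

We have already noted \eqref{suppf}. Since $|\gamma|\le1$, it implies that $E$ is supported in $\{|p-p^0|\le5\delta\}$. A line in the support of $e^+$ passes through a point $x_j(z)$ with $z\in B$. Thus \eqref{suppe} follows from the first claim of Lemma \ref{phase}(ii) and the inequality $\rho\le\delta^4$. This proves Proposition \ref{step}, and with it Theorem \ref{nonunique}. \qed

\end{document}
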